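\documentclass[12pt,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{theorem}{Theorem}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\bx}{\mathbf{x}}
\newcommand{\by}{\mathbf{y}}
\newcommand{\Ht}{\widetilde H}

\begin{document}

\title{Extractors in Paley graphs: an explicit model}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
The Paley graph conjecture predicts that about half of the sums $x+y$ are quadratic residues whenever $x$ and $y$ range over subsets of $\Z/p\Z$ of size at least $\log^C p$. Mrazovi\'c proved this with a random set in place of the residues. We prove it, to any fixed accuracy, with an explicit set. For every $\epsilon>0$ we construct $A\subset\Z/N\Z$, with membership decidable in time polynomial in $\log N$, such that the proportion of $(x,y)\in X\times Y$ with $x+y\in A$ is within $\epsilon$ of $\frac12$ for all $X,Y$ of size at least $\log^{C(\epsilon)}N$. This gives explicit circulant graphs of every order with polylogarithmic clique and independence numbers. The main new ingredient is a sampler for integers which has a logarithmic seed and respects addition up to a few carries.
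\end{abstract}

\maketitle

\section{Introduction}

Let $\chi$ be the quadratic character modulo a prime $p$. The evaluation of Gauss sums gives
$$\Big|\sum_{x\in X}\sum_{y\in Y}\chi(x+y)\Big|\leq\sqrt{p|X||Y|}$$
for all $X,Y\subset\Z/p\Z$. Thus the residues contain about half of the sums $x+y$ once $X$ and $Y$ are much larger than $\sqrt p$. The Paley graph conjecture (see \cite{CG88,Mra16}), in its strong form, asserts that size $\log^Cp$ is enough. It is open even for size $p^{0.49}$.

Mrazovi\'c \cite{Mra16} showed that a random subset of a group of order $N$ has the conjectured property for sets of size $\log^{2+\delta}N$. For abelian groups, Konyagin and Shkredov \cite{KS18} lowered the exponent to $1+\delta$. Much of the interest of the conjecture, however, is that it concerns a set one can write down. We show that the property holds, to any fixed accuracy, for an explicit set.

\begin{theorem}\label{T:main}
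For every $\epsilon>0$ there are a constant $C$ and sets $A_N\subset\Z/N\Z$ with the following properties for all large $N$. Given $N$ and $w$, a deterministic algorithm decides whether $w\in A_N$ in time $\log^CN$. For all $X,Y\subset\Z/N\Z$ with $|X|,|Y|\geq\log^CN$,
$$\Big|\#\{(x,y)\in X\times Y\colon x+y\in A_N\}-\tfrac12|X||Y|\Big|\leq\epsilon|X||Y|.$$
\end{theorem}

The size condition is optimal up to the value of $C$, since every two-colouring of $K_{N,N}$ has a monochromatic complete bipartite subgraph with parts of size of order $\log N$. The theorem says nothing about the quadratic residues themselves, and $C$ depends on $\epsilon$.

In the language of computer science, $1_{A_N}$ is a \emph{sumset extractor} for logarithmic min-entropy. For the group $\mathbb F_2^n$, Chattopadhyay and Liao \cite{CL22} constructed such extractors for polylogarithmic entropy, building on the two-source extractor of Chattopadhyay and Zuckerman \cite{CZ19}. Li \cite{Li23} then reached logarithmic entropy. For $\Z/p\Z$, all earlier results known to us need sets of size a power of $p$, even when the source has additive structure \cite{BGLZ15}. The recent extractors of Lewko \cite{Lew26} and Li \cite{Li26} have much smaller error than ours, but they also work at sizes which are a power of the size of the ambient space.

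The constructions in $\mathbb F_2^n$ depend on linear hash functions: the hash of $x+y$ is determined by short hashes of $x$ and $y$. Carries destroy this property when the same functions are applied to the digits of an integer. Reduction modulo a random prime does respect addition, but the usual collision estimate shows only that it retains as many bits of entropy as were spent on choosing the prime. We need to retain arbitrarily many times more, with polynomially small error. In $\mathbb F_2^n$ this is achieved by the algebraic condensers of \cite{GUV09}. Our main task is to construct a replacement over the integers.

This replacement is Proposition~\ref{P:sampler}. In Section~\ref{S:main} we deduce Theorem~\ref{T:main} from it and from Proposition~\ref{P:breaker}, following the general plan of \cite{CZ19,BDT17,CL22}. Proposition~\ref{P:sampler} is proved in Section~\ref{S:sampler}. Proposition~\ref{P:breaker}, which adapts known arguments to integer sums, is proved in Section~\ref{S:breaker}. Section~\ref{S:comments} lists some open problems.

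The construction also gives a substitute for the Paley graph as a Ramsey graph. For prime $N$ we know of no earlier explicit circulant graph in which the bound below is $N^{o(1)}$.

\begin{theorem}\label{T:ramsey}
There is an absolute constant $C$ such that for every large $N$ there is a circulant graph on $\Z/N\Z$, with adjacency decidable in time $\log^CN$, which has no clique and no independent set of size $\log^CN$.
\end{theorem}

\section{Notation and tools}\label{S:notation}

Logarithms are to base $2$. A \emph{$\nu$-bit integer} is an integer in $[0,2^\nu)$. Throughout, $n=2^L$ is a large power of two, $\Omega$ is the set of $n$-bit integers, and \emph{explicit} means computable in time polynomial in $n$. A \emph{rectangle} is a product set $X'\times Y'$. Short strings are padded with zeros when necessary.

All random variables take finitely many values. We say that $V$ is \emph{$\eta$-uniform given $Z$} if $(V,Z)$ is within $\eta$ in total variation of $(U,Z)$, where $U$ is uniform and independent of $Z$. We write
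$$H_\infty(V)=-\log\max_v\PP(V=v),\qquad \Ht(V\mid Z)=-\log\E\max_v\PP(V=v\mid Z).$$
Conditioning on a further $m$ bits lowers $\Ht$ by at most $m$, and conditioning on less cannot lower it. Also $H_\infty(V\mid Z=z)\geq\Ht(V\mid Z)-m$ outside a set of $z$ of probability $2^{-m}$; see \cite{DORS08}.

We use three published constructions. Each is computable in time polynomial in the length of its input, and $c_0\geq2$ is an absolute integer constant.

\begin{lemma}[Guruswami, Umans and Vadhan \cite{GUV09}]\label{L:ext}
For $0<\theta\leq\frac12$ and $e\geq c_0\log(m/\theta)$ there is a map $E\colon\{0,1\}^m\times\{0,1\}^e\to\{0,1\}^d$ with the following property. If $H_\infty(V)\geq c_0(d+\log(1/\theta))$ and $S$ is uniform and independent of $V$, then $E(V,S)$ is $\theta$-uniform given $S$.
\end{lemma}

\begin{lemma}[Zuckerman \cite{Zuc07}]\label{L:disp}
For large $a$ and $2^{-a}\leq\theta\leq\frac14$ there is a list of $D=2^{c_0a}$ tuples, each consisting of $O(a/\log(1/\theta))$ elements of $\{0,1\}^a$, such that a subset of $\{0,1\}^a$ of density at most $\theta$ contains all the entries of at most $D^{1/3}$ of the tuples.
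\end{lemma}

This is Zuckerman's low-degree disperser, with entropy rate $\frac13$ and output truncated to $a$ bits. The third tool is Li's two-source non-malleable extractor; in \cite{Li23} the constant $0.9$ can be any number above $\frac23$.

\begin{lemma}[Li \cite{Li23}]\label{L:nm}
There is an absolute constant $0<c_2<1$ such that for large $d$ and $c_2^{-1}\log d\leq k\leq d/2$ there is a map $\mathrm{nm}\colon\{0,1\}^d\times\{0,1\}^d\to\{0,1\}^{\lfloor c_2k\rfloor}$ with the following property. Let $V_1,V_2$ be independent, with $H_\infty(V_1)\geq0.9d$ and $H_\infty(V_2)\geq k$. Let $f_1,f_2$ map $\{0,1\}^d$ to itself, and suppose that $f_2$ has no fixed point. Then $\mathrm{nm}(V_1,V_2)$ is $2^{-c_2k}$-uniform given $\mathrm{nm}(f_1(V_1),f_2(V_2))$.
\end{lemma}

\section{The main argument}\label{S:main}

We first prove a version of Theorem~\ref{T:main} for the integers.

\begin{theorem}\label{T:integers}
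For every $\epsilon>0$ there is a constant $C$ such that for large $n$ there is an explicit set $A\subset\Omega$ with the following property. If $X,Y\subset\Z$ satisfy $X+Y\subset\Omega$ and $|X|,|Y|\geq n^C$, then the proportion of $(x,y)\in X\times Y$ with $x+y\in A$ is within $\epsilon$ of $\frac12$.
\end{theorem}

We need two definitions. A \emph{program with $\gamma$ divisions} starts from an integer $w$ and performs a fixed sequence of operations. Each operation either forms an integer linear combination of numbers already computed, or divides one of them by a fixed positive integer, keeping the quotient and the remainder. At most $\gamma$ operations are divisions. A map $s$ on $\Omega$ is \emph{$(\gamma,m)$-almost additive} if such a program computes integers $z_1,\dots,z_k$ whose residues modulo some fixed $q$ determine $s(w)$, where $q^k\leq2^m$.

A family of maps $(h_i)_{i\in I}$ with a common domain is \emph{$(\Lambda,\theta,\Lambda')$-recoverable} if the following holds. For any sets $\mathcal L_i$ of size at most $\Lambda$, at most $\Lambda'$ points $w$ satisfy $h_i(w)\in\mathcal L_i$ for more than a proportion $\theta$ of the indices $i$.

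\begin{proposition}\label{P:sampler}
There is an absolute integer constant $c_1$ with the following property. Let $\lambda\geq1$ be a fixed integer, let $n$ be large, and put $d=\lambda L$ and $a=c_1L$. Then there is an explicit $(2^d/n,\,c_1/n,\,2^{c_1d})$-recoverable family of $(c_1L,c_1d)$-almost additive maps
$$s_i\colon\Omega\to\{0,1\}^d,\qquad i\in\{0,1\}^a.$$
\end{proposition}

The essential point is that neither the number of maps nor the bound on the number of divisions depends on $\lambda$. The second proposition turns one nearly uniform string into a sign which is nearly independent of several related signs.

\begin{proposition}\label{P:breaker}
For all integers $\tau,\mu\geq1$ there is an integer $\lambda$ such that for large $n$, with $\ell=\mu L$ and $d=\lambda L$, there is an explicit map
$$F\colon\Omega\times\{0,1\}^d\times\{0,1\}^\ell\to\{-1,1\}$$
with the following property. Let $\bx,\by$ be independent random integers with $\bx+\by\in\Omega$ and $H_\infty(\bx)\geq d$. Let $s^0,\dots,s^\tau\in\{0,1\}^d$ be functions of $\by$, with $H_\infty(s^0)\geq d-\ell$. Let $\omega^0,\dots,\omega^\tau\in\{0,1\}^\ell$ be fixed, with $\omega^j\neq\omega^0$ for $j\geq1$. Then $F(\bx+\by,s^0,\omega^0)$ is $O_\tau(2^{-\ell})$-uniform given $(F(\bx+\by,s^j,\omega^j))_{1\leq j\leq\tau}$.
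\end{proposition}

Carries are handled by a familiar observation about comparing two independent numbers.

\begin{lemma}\label{L:compare}
Let $f$ and $g$ be real functions on finite sets $X$ and $Y$. By splitting each of $X$ and $Y$ in two, we can partition $X\times Y$ into four rectangles, one of which has density at least $\frac14$ and satisfies $f(x)\geq g(y)$ either everywhere or nowhere.
\end{lemma}

\begin{proof}
Let $m$ be a median of $f$. If $g\leq m$ on at least half of $Y$, take $\{f\geq m\}\times\{g\leq m\}$. Otherwise take $\{f\leq m\}\times\{g>m\}$.
\end{proof}

\begin{lemma}\label{L:rect}
Let $s$ be $(\gamma,m)$-almost additive, let $X+Y\subset\Omega$, and let $\ell\geq1$ be an integer. All but a proportion $2^{-\ell}$ of $X\times Y$ can be covered by at most $2^{12(\gamma+\ell)}$ disjoint rectangles, such that on each of them $s(x+y)$ is determined by $y$ and an $m$-bit function $\alpha(x)$.
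\end{lemma}

\begin{proof}
Run the program on $x+y$, maintaining a rectangle on which every number computed so far has the form $u(x)+v(y)$ with $u,v$ integer valued. Linear combinations preserve this form. To divide by $P$, write $u=Pu_1+u_0$ and $v=Pv_1+v_0$ with $0\leq u_0,v_0<P$. The quotient and remainder have the required form on any rectangle where the truth of $u_0(x)\geq P-v_0(y)$ is constant.

In each round, split every unfinished rectangle by Lemma~\ref{L:compare} and perform the next division on the distinguished part. Call this a success, and count all rounds after the program finishes as successes too. For a uniformly random pair $(x,y)$, each round succeeds with conditional probability at least $\frac14$. The number $W$ of successes in $T=6(\gamma+\ell)$ rounds therefore satisfies $\E2^{-W}\leq(7/8)^T\leq2^{-\gamma-\ell}$, so $\PP(W<\gamma)\leq2^{-\ell}$. There are at most $4^T$ rectangles. On a finished one, let $\alpha(x)$ record the $x$-summands of $z_1,\dots,z_k$ modulo $q$.
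\end{proof}

\begin{proof}[Proof of Theorem~\ref{T:integers}]
The set $A$ will be defined by a majority vote, as in \cite{Vio14,BDT17}. By the method of moments there are $t\geq1$ and $\eta>0$, depending only on $\epsilon$, with the following property. If the first $t$ moments of a random variable $S$ are within $\eta$ of those of a standard Gaussian, then
\begin{equation}\label{E:moments}
\PP(S>\eta)\geq\tfrac12-\tfrac\epsilon2\qquad\text{and}\qquad\PP(S<-\eta)\geq\tfrac12-\tfrac\epsilon2.
\end{equation}

\emph{The construction.} Apply Lemma~\ref{L:disp} with $a=c_1L$ and $\theta=c_1/n$. We obtain $D=2^{c_0a}$ tuples $(i(\rho,1),\dots,i(\rho,B))$, where $1\leq\rho\leq D$. After repeating entries we may take $B$ to be an absolute constant. Put
$$\tau=tB,\quad \ell_0=t\log D,\quad \delta=2^{-\ell_0},\quad M=2^{12(c_1L+\ell_0)},\quad \ell=\ell_0+L+\tau(\log M+L).$$
Then $\ell/L$ is an integer depending only on $\epsilon$. Take $d$ and $F$ from Proposition~\ref{P:breaker}, and then take the maps $s_i$ from Proposition~\ref{P:sampler} for this $d$. Give the pairs $(\rho,j)$ distinct names $\omega(\rho,j)\in\{0,1\}^\ell$, and define
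$$r_\rho(w)=\prod_{j=1}^BF\big(w,\,s_{i(\rho,j)}(w),\,\omega(\rho,j)\big),\qquad A=\Big\{w\in\Omega\colon\sum_{\rho=1}^Dr_\rho(w)>0\Big\}.$$
This set is explicit. Choose $C$ so that $n^C\geq2^{d+\ell_0}(M2^{c_1d})^\tau$. Fix $X,Y$ as in the theorem, and let $(x,y)$ be uniform on $X\times Y$.

\emph{Almost all tuples contain a good index.} For each $i$, apply Lemma~\ref{L:rect} to $s_i$ with error $\delta$. This gives at most $M$ rectangles, each with its function $\alpha$. Call $i$ \emph{good} at $(x,y)$ if $(x,y)$ lies in one of these rectangles $X'\times Y'$ and
\begin{equation}\label{E:good}
\#\{y'\in Y'\colon s_i(x+y')=s_i(x+y)\}\leq n2^{-d}|Y|.
\end{equation}
Whether this holds depends only on the rectangle, $\alpha(x)$ and $y$.

For fixed $x$, let $\mathcal L_i$ be the set of values which $s_i(x+\cdot)$ takes on more than $n2^{-d}|Y|$ elements of $Y$. Then $|\mathcal L_i|\leq2^d/n$. By recoverability, for all but $2^{c_1d}=o(|Y|)$ values of $y$, we have $s_i(x+y)\in\mathcal L_i$ for at most a proportion $c_1/n$ of the indices. The probability that $(x,y)$ is left uncovered for some $i$ is at most $2^a\delta=o(1)$. Hence, with probability $1-o(1)$, the indices which are not good have density at most $c_1/n$. In that case all but $D^{1/3}$ tuples contain a good index.

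Put $\tilde r_\rho=r_\rho(x+y)$ if tuple $\rho$ contains a good index, and otherwise let $\tilde r_\rho$ be a new independent uniform sign. We have shown that
\begin{equation}\label{E:close}
\PP\Big(\Big|\sum_\rho r_\rho(x+y)-\sum_\rho\tilde r_\rho\Big|>2D^{1/3}\Big)=o(1).
\end{equation}

\emph{The modified signs are almost $t$-wise independent.} We claim that for every set $J$ of between $1$ and $t$ tuples,
\begin{equation}\label{E:indep}
\E\prod_{\rho\in J}\tilde r_\rho=O(\delta).
\end{equation}
These tuples have at most $\tau$ entries in total. Discard the pairs $(x,y)$ left uncovered for one of the entries, which have probability at most $\tau\delta$. For the remaining pairs record, for each entry, its rectangle, its value $\alpha(x)$, and whether it is good. The level sets of this record are rectangles, which we call \emph{cells}.

A given $x$ occurs in at most $(2M)^\tau$ cells, and a given $y$ in at most $(M2^{c_1d})^\tau$ cells. After discarding a further probability $2\delta$, we may therefore consider only cells $X''\times Y''$ with
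$$|Y''|\geq\delta(2M)^{-\tau}|Y|,\qquad|X''|\geq\delta(M2^{c_1d})^{-\tau}|X|\geq2^d.$$
Condition on such a cell. If some tuple in $J$ has no good index, the product in \eqref{E:indep} has mean zero. Otherwise it is a product of at most $\tau$ values of $F$ with distinct names. On the cell, $x$ and $y$ are independent and all the strings $s_i(x+y)$ involved are functions of $y$. By \eqref{E:good}, the string belonging to a good entry has min-entropy at least
$$d-L-\ell_0-\tau\log(2M)\geq d-\ell.$$
Proposition~\ref{P:breaker}, with dummy entries added if needed, shows that the product has mean $O(2^{-\ell})$. This proves \eqref{E:indep}.

\emph{Conclusion.} Put $S=D^{-1/2}\sum_\rho\tilde r_\rho$. By \eqref{E:indep}, its first $t$ moments differ from those of the corresponding sum of independent signs by $O(D^{t/2}\delta)=o(1)$. They therefore tend to the Gaussian moments, and \eqref{E:moments} holds for large $n$. Since $2D^{1/3}<\eta D^{1/2}$, \eqref{E:close} shows that each of the events $x+y\in A$ and $x+y\notin A$ has probability at least $\frac12-\frac\epsilon2-o(1)$.
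\end{proof}

\begin{proof}[Proof of Theorems~\ref{T:main} and~\ref{T:ramsey}]
Let $n$ be the least power of two with $2^n\geq N$, and identify $\Z/N\Z$ with $\{0,\dots,N-1\}$. Take $A$ from Theorem~\ref{T:integers} with error $\epsilon/2$, and let $A_N=A\cap[0,N)$.

Applying Lemma~\ref{L:compare} repeatedly, we cover all but a proportion $\epsilon/4$ of $X\times Y$ by $O_\epsilon(1)$ disjoint rectangles, on each of which $x+y\geq N$ holds everywhere or nowhere. At the cost of another $\epsilon/4$ we keep only rectangles $X'\times Y'$ whose density is at least a positive constant depending on $\epsilon$. On each of these, apply Theorem~\ref{T:integers} to $X'$ and either $Y'$ or $Y'-N$. After increasing $C$, this proves Theorem~\ref{T:main}.

For Theorem~\ref{T:ramsey}, take $A$ and $C$ from Theorem~\ref{T:integers} with $\epsilon=\frac14$. Join two residues when their circular distance lies in $A$, and put $K=\lceil n^C\rceil$. Among any $4K$ vertices, some $2K$ lie in the same one of the intervals $[0,N/2)$ and $[N/2,N)$. Let $Y$ be the smallest $K$ of these and $X$ the largest $K$. The distances between $X$ and $Y$ are the numbers $x+(-y)$, so both edges and non-edges occur.
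\end{proof}

\section{Proof of the main proposition}\label{S:sampler}

We shorten the input in two stages. The first uses residues modulo small primes to pass from $n$ bits to a power of $L$. The second uses derivatives of polynomials to reach $O(d)$ bits. Implied constants in this section are absolute, and $n$ is large in terms of $\lambda$. All index sets have size a power of two.

Recoverability is preserved by composition. Suppose that $(h_i)$ is $(\Lambda',\theta,\Lambda'')$-recoverable and $(g_j)$ is $(\Lambda,\theta',\Lambda')$-recoverable. Then
\begin{equation}\label{E:compose}
(g_j\circ h_i)_{i,j}\ \text{ is $(\Lambda,\theta+\theta',\Lambda'')$-recoverable.}
\end{equation}
Indeed, given lists $\mathcal L_{ij}$, apply the property of $(h_i)$ to the lists $\mathcal L_i=\{z\colon\PP_j(g_j(z)\in\mathcal L_{ij})>\theta'\}$, which have size at most $\Lambda'$.

For the first stage we use a pointwise notion. Call a family $(h_i)$ \emph{$(K,\theta)$-decodable} if for every set $S$ of at most $K$ inputs there are maps $\psi_i$ such that
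$$\PP_i\big(\psi_i(h_i(w))\neq w\big)\leq\theta\qquad\text{for every }w\in S.$$
The maps $\psi_i$ may depend on $S$ and need not be efficient. When two such families are composed with independent indices, their errors add, because the image of $S$ again has size at most $K$.

The next lemma is an arithmetic form of the condenser of Ta-Shma, Umans and Zuckerman \cite{TUZ07}. Its proof uses the designs of Nisan and Wigderson \cite{NW94} and the halving rule from learning theory \cite{Lit88}.

\begin{lemma}\label{L:primes}
Let $L^{40}\leq\nu\leq n$ and $\log K\leq L^2/4$. There is an explicit $(K,L^{-2})$-decodable family of $\nu^{O(1)}$ maps on the $\nu$-bit integers, each of the form $w\mapsto w\bmod P$ with $P\leq2^{\lfloor\sqrt\nu\rfloor}$.
\end{lemma}

\begin{proof}
Choose $b$ with $4\nu\leq2^b<8\nu$, and a power of two $r$ with $L^4\leq r<2L^4$. Index the first $2^b$ primes as $p_z$, $z\in\{0,1\}^b$. They are at most $2^{2b}$. Distinct $\nu$-bit integers are congruent modulo fewer than $\nu$ primes, and so modulo at most a quarter of the $p_z$.

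Choose sets $I_1,\dots,I_r\subset\{1,\dots,32b\}$ of size $b$, with pairwise intersections of size at most $b/4$. A random $b$-set meets a given one in more than $b/4$ points with probability at most $2^b32^{-b/4}=2^{-b/4}<1/r$. Hence the sets can be chosen greedily, in time $\nu^{O(1)}$. For $\sigma\in\{0,1\}^{32b}$, write $p(\sigma,j)=p_{\sigma|_{I_j}}$.

Our maps are indexed by pairs $(i,\sigma)$ with $1\leq i\leq r$. Let $P$ be the product of the distinct primes $p(\sigma',j)$, where $j<i$ and $\sigma'$ agrees with $\sigma$ outside $I_i$. There are at most $r2^{b/4}$ such primes, so $\log P\leq2br2^{b/4}\leq\lfloor\sqrt\nu\rfloor$.

Fix $S$ with $|S|\leq K$, and $w\in S$. Given $\sigma$, we predict the residues of $w$ modulo $p(\sigma,1),\dots,p(\sigma,r)$ in turn. At step $i$, consider the elements of $S$ congruent to $w$ modulo $p(\sigma,j)$ for every $j<i$. Predict their most common residue modulo $p(\sigma,i)$, breaking ties in favour of the least. Each mistake at least halves the set under consideration, which always contains $w$. There are thus at most $\log K$ mistakes, and for random $(i,\sigma)$ the prediction at step $i$ is wrong with probability at most $(\log K)/r$.

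Now let $\sigma'$ range over the $2^b$ strings which agree with $\sigma$ outside $I_i$. The prime $p(\sigma',i)$ takes each value $p_z$ once. The corresponding predictions at step $i$ are all determined by $S$, $i$, $\sigma$ and $w\bmod P$. By Markov's inequality, at least three quarters of them are correct, except with probability $4(\log K)/r\leq L^{-2}$ over $(i,\sigma)$. At most one $\nu$-bit integer agrees with three quarters of the predictions, since two would be congruent modulo half of the $p_z$. The decoder returns this integer.
\end{proof}

The error in Lemma~\ref{L:primes} is only a negative power of $L$, and we need $1/n$. We reduce it by keeping several outputs at once, as in \cite{RRV99}.

\begin{lemma}\label{L:first}
Let $\Lambda$ be a positive integer with $\log\Lambda\leq L^{3/2}$. There is an explicit $(\Lambda,1/n,n^2\Lambda)$-recoverable family of $n^{O(1)}$ maps from $\Omega$ to the $L^{41}$-bit integers, each computed by a program with $O(L)$ divisions.
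\end{lemma}

\begin{proof}
Put $K=n^2\Lambda$. Starting from $\nu=n$, compose the families of Lemma~\ref{L:primes} until the length falls below $L^{40}$. Since $\log\nu$ at least halves at each step, there are $O(\log L)$ steps, and the total index length $a'$ is $O(L)$. We may assume $a'\geq L$. The resulting family $(h_i)$ is $(K,1/L)$-decodable, and each of its maps uses $O(\log L)$ divisions.

Apply Lemma~\ref{L:disp} to its index set with $\theta=1/L$. This gives $n^{O(1)}$ tuples $(i_1,\dots,i_u)$ with $u=O(L/\log L)$. To each tuple associate the map
$$w\mapsto\sum_{j=1}^u2^{(j-1)L^{40}}h_{i_j}(w).$$
It uses $O(u\log L)=O(L)$ divisions, has at most $L^{41}$ output bits, and determines every $h_{i_j}(w)$.

Suppose that lists of size at most $\Lambda$ are given, and that $S$ is a set of $K$ integers, each of which lands in the list for more than a proportion $1/n$ of the tuples. Take decoders $\psi_i$ for $S$. For each $w\in S$, the proportion of tuples on which all $u$ decoders fail is at most $2^{-2c_0a'/3}\leq1/(2n)$. So for a random tuple, the expected number of $w\in S$ which land in the list and are returned by some decoder exceeds $K/(2n)$. But for every tuple this number is at most $u\Lambda<K/(2n)$, a contradiction.
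\end{proof}

The second stage uses the argument of Kalev and Ta-Shma \cite{KT22}. We need it over $\mathbb Q$ and with a small set of evaluation points, so we give the proof.

\begin{lemma}\label{L:jets}
Let $\mathbb F$ be $\mathbb Q$ or a prime field with more than $n^3$ elements. Let $v\leq n$, and suppose that $\binom{n+k}{k}>n^3\Lambda$. On the polynomials over $\mathbb F$ of degree less than $v$, the family
$$J_y(f)=\big(f(y),f'(y),\dots,f^{(k-1)}(y)\big),\qquad y=0,1,\dots,n^3-1,$$
is $(\Lambda,1/n,n^4\Lambda)$-recoverable.
\end{lemma}

\begin{proof}
Given lists $\mathcal L_y$, counting coefficients provides a nonzero polynomial $Q(Z_0,\dots,Z_{k-1})$ of total degree at most $n$ which vanishes on all of them. Put $Q_0=Q$. While $Q_i$ is not constant, let $Z_{j_i}$ be the variable of largest index occurring in it, and put $Q_{i+1}=\partial Q_i/\partial Z_{j_i}$. By the assumption on the characteristic, this process ends with a nonzero constant after at most $n$ steps.

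Write $Q_i[f]=Q_i(f,f',\dots,f^{(k-1)})$, a univariate polynomial of degree less than $n^2$. Suppose that $J_y(f)\in\mathcal L_y$ for more than $n^2$ values of $y$. Then $Q_0[f]=0$, so there is an $i$ with $Q_i[f]=0$ and $Q_{i+1}[f]\neq0$. We can choose $y$ with $J_y(f)\in\mathcal L_y$ and $Q_{i+1}[f](y)\neq0$.

Differentiate the identity $Q_i[f]=0$ a total of $m\geq1$ times. This expresses $Q_{i+1}[f]\cdot f^{(j_i+m)}$ as a polynomial in lower derivatives of $f$. Hence $i$, $y$ and $J_y(f)$ determine every derivative of $f$ at $y$, and therefore determine $f$. There are at most $n\cdot n^3\cdot\Lambda$ choices for these data.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{P:sampler}]
Put $\Lambda_0=2^{2c_0d}$, $\Lambda_1=n^{400}\Lambda_0$ and $k=4c_0\lambda+807$. For large $n$ we have $\binom{n+k}k\geq n^{k/2}>n^3\Lambda_1$. So Lemma~\ref{L:jets} applies with this $k$ to every list size up to $\Lambda_1$. We compose four kinds of maps.

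First apply Lemma~\ref{L:first} with $\Lambda=\Lambda_1$. This leaves an integer with at most $L^{41}$ bits.

Next, as long as the current length $\nu$ exceeds $L^2$, do the following. Split the integer into $v=\lceil\sqrt L\rceil$ digits of $b=\lceil\nu/v\rceil$ bits, using at most $v$ divisions. Regard these as the coefficients of a polynomial $f$, and apply $J_y$ over $\mathbb Q$. The $k$ outputs are integer linear combinations of the digits. They are nonnegative and less than $2^bv^vn^{3v}\leq2^{b+4vL}$. Pack them linearly into one integer, whose length is at most
$$k(b+4vL)\leq10k\nu/\sqrt L\leq\nu/L^{0.4}.$$
After at most $98$ such rounds the length is at most $L^2$.

Now split the integer into $L$ digits of $L$ bits, and apply $J_y$ once more, this time modulo a prime $q$ with $n^3<q<2n^3$. The output is a list of $k$ residues modulo $q$, and $q^k=2^{O(d)}$. Up to this point we have used $O(L)$ divisions.

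Finally, write these residues as a string of $O(d)$ bits and apply Lemma~\ref{L:ext}, with error $1/n$, output length $d$ and seed length $2c_0L$. Indexed by the seed, these last maps are $(2^d/n,2/n,\Lambda_0)$-recoverable. Otherwise, the uniform distribution on the offending strings would have min-entropy at least $2c_0d\geq c_0(d+L)$, and membership in the lists would distinguish the output from uniform with advantage greater than $1/n$.

We apply \eqref{E:compose}, working backwards. Each of the at most $99$ uses of Lemma~\ref{L:jets} multiplies the list size by $n^4$ and adds $1/n$ to the error. In particular, the list size stays below $\Lambda_1$. The whole family is therefore $(2^d/n,102/n,n^2\Lambda_1)$-recoverable, and $n^2\Lambda_1=2^{O(d)}$. Its maps are $(O(L),O(d))$-almost additive and its index length is $O(L)$. Choose $c_1$ large enough, and repeat maps to make the index length exactly $c_1L$.
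\end{proof}

\section{Breaking correlations}\label{S:breaker}

We now prove Proposition~\ref{P:breaker}. The argument is modelled on the affine correlation breakers of \cite{CL22}, with reduction modulo primes in place of linear maps. The passage from one competing value to several is the merging technique of \cite{CS16,CL16}.

Put $e=2c_0\ell$. Choose $m,\ell_1,\ell_2,d$ in this order, each a sufficiently large integer multiple of the preceding term of $e,m,\ell_1,\ell_2,d$. The multipliers depend only on $\tau$, and we take $\ell_1$ divisible by $8$. Let $\mathrm{nm}$ be the map of Lemma~\ref{L:nm} with $k=\ell_1/8$, truncated to $m$ bits. Let $E\colon\{0,1\}^d\times\{0,1\}^e\to\{0,1\}^e$ be the map of Lemma~\ref{L:ext} with error $2^{-\ell}$.

To define $F(w,s,\omega)$, use the first $\ell_1$ bits of $s$ to select a prime $p$ among the first $2^{\ell_1}$ primes. Use the first $\ell_2$ bits of $s$ to select a prime $\bar p$ among the first $2^{\ell_2}$ primes. Put
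$$g=w\bmod p,\qquad\bar g=w\bmod\bar p,\qquad R=\mathrm{nm}\big(s,(g,\omega)\big).$$
Here $g$ and $\bar g$ are written with $2\ell_1$ and $2\ell_2$ bits. Let $u_0$ be the first $e$ bits of $R$, and for $1\leq h\leq2\tau$ put
$$u_h=\begin{cases}E(\bar g,u_{h-1})&\text{if $h$ is odd,}\\ E(R,u_{h-1})&\text{if $h$ is even.}\end{cases}$$
The sign $F(w,s,\omega)$ is given by the first bit of $u_{2\tau}$. All the primes are at most $n^{O(1)}$, so $F$ is explicit.

A superscript $j$ will refer to the computation on $(\bx+\by,s^j,\omega^j)$. We repeatedly condition on quantities which, given the earlier ones, are functions of $\bx$ alone or of $\by$ alone. This keeps $\bx$ and $\by$ independent.

\emph{Step 1: the residues have high entropy.} Let $Z_0$ record, for every $j$, the first $\ell_2$ bits of $s^j$ and the residues of $\by$ modulo $p^j$ and $\bar p^j$. It is a function of $\by$ with at most $5(\tau+1)\ell_2$ bits. Given $Z_0$, all the $g^j$ and $\bar g^j$ are functions of $\bx$.

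Each value of $p^0$ has probability at most $2^{\ell-\ell_1}$. Two distinct values of $\bx$ differ by less than $2^n$, so their difference has fewer than $n$ prime factors. Thus, on average over $\by$, two independent copies of $\bx$ are congruent modulo $p^0$ with probability at most $2^{-d}+n2^{\ell-\ell_1}$. The largest atom of a distribution is at most the square root of its collision probability. It follows that $\Ht(g^0\mid\by)\geq\ell_1/3$, and the same argument applies to $\bar g^0$. Hence
\begin{equation}\label{E:entropies}
\Ht(g^0\mid Z_0)\geq\ell_1/3,\qquad\Ht(\bar g^0\mid Z_0)\geq\ell_2/3,\qquad\Ht(s^0\mid Z_0)\geq0.9d+m.
\end{equation}

\emph{Step 2: one competitor.} Put $Z_1=(Z_0,g^0,\dots,g^\tau)$. Given $Z_1$, all the $R^j$ are functions of $\by$. We show that for each $j\geq1$,
\begin{equation}\label{E:pair}
R^0\text{ is $3\cdot2^{-m}$-uniform given }(Z_1,R^j).
\end{equation}
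By \eqref{E:entropies}, outside a set of values of $Z_0$ of probability $2\cdot2^{-m}$, the conditional min-entropies of $s^0$ and $g^0$ are at least $0.9d$ and $2k$ respectively. Fix such a value. Let $\xi$ be a character of $\mathbb F_2^m\times\mathbb F_2^m$ which is nontrivial on the first factor, and put $\phi(\bx)=\E(\xi(R^0,R^j)\mid\bx)$.

Condition on any event $\mathcal E$ about $\bx$ of probability at least $2^{-k}$. Then $g^0$ still has min-entropy at least $k$. The passages from $s^0$ to $s^j$ and from $(g^0,\omega^0)$ to $(g^j,\omega^j)$ are given by independent random maps. The second has no fixed point, because $\omega^j\neq\omega^0$. Averaging Lemma~\ref{L:nm} over these maps gives $|\E(\phi\mid\mathcal E)|\leq2\cdot2^{-c_2k}$.

Apply this to the events $\phi>0$ and $\phi<0$, using $|\phi|\leq1$ if either has probability below $2^{-k}$. We get $\E|\phi|\leq6\cdot2^{-c_2k}$. Summing over $\xi$, Fourier inversion shows that $R^0$ is $6\cdot2^{2m-c_2k}$-uniform given $(\bx,R^j)$. This error is at most $2^{-m}$, and $(\bx,Z_0)$ determines $Z_1$, so \eqref{E:pair} follows. In particular, using also \eqref{E:entropies},
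\begin{equation}\label{E:sources}
\Ht(R^0\mid Z_1,R^j)\geq m-2,\qquad\Ht(\bar g^0\mid Z_1)\geq\ell_2/3-2(\tau+1)\ell_1\geq m.
\end{equation}

\emph{Step 3: all competitors.} Let $T_h$ consist of $Z_1$ and all the $u_i^j$ with $i<h$ and $0\leq j\leq\tau$. Given $T_h$, the strings $u_h^j$ are functions of $\by$ for even $h$ and of $\bx$ for odd $h$. We prove by induction that
\begin{equation}\label{E:induct}
u_h^0\text{ is $O_\tau(2^{-\ell})$-uniform given $T_h$ and }(u_h^j)_{1\leq j\leq h/2}.
\end{equation}
The case $h=0$ follows from \eqref{E:pair}.

Suppose that \eqref{E:induct} holds for some $h<2\tau$. Besides the variables listed there, condition on $(u_{h+1}^j)_{1\leq j\leq h/2}$ and, if $h$ is odd, on $R^{(h+1)/2}$. Of the two variables $\bx$ and $\by$, one determines $u_h^0$, and these additional quantities are functions of the other. So $u_h^0$ remains nearly uniform. It also remains independent of the string $V$ from which $u_{h+1}^0$ is extracted, namely $\bar g^0$ for even $h$ and $R^0$ for odd $h$.

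Apart from the variables appearing in \eqref{E:sources}, we have conditioned on at most $(2\tau+1)(\tau+1)e$ bits. Hence $V$ has conditional entropy $\Ht$ at least $m/2\geq c_0(e+\ell)+\ell$. By Lemma~\ref{L:ext}, the string $u_{h+1}^0=E(V,u_h^0)$ is nearly uniform given these variables and $u_h^0$. The error has increased by at most $2\cdot2^{-\ell}$.

Now $u_{h+1}^0$ is a function of one of $\bx,\by$, and the remaining $u_h^j$ are functions of the other, so we may condition on them too. At this point we know $T_{h+1}$. If $h$ is odd, we also know $R^{(h+1)/2}$, and hence $u_{h+1}^{(h+1)/2}$. This proves \eqref{E:induct} for $h+1$. The case $h=2\tau$ gives Proposition~\ref{P:breaker}.\qed

\section{Further comments}\label{S:comments}

A distribution with large min-entropy is a mixture of uniform distributions on large sets \cite{CG88}. Theorem~\ref{T:main} therefore applies to any two independent random residues of min-entropy at least $C'\log\log N$, where $C'$ depends on $\epsilon$. It also applies to sets which decompose as sums. For example, $A_N$ contains about half of every Hilbert cube $\{w+\sum_{i\in I}v_i\colon I\subset\{1,\dots,r\}\}$ with distinct subset sums and $r\geq2C\log\log N+2$. To see this, divide the generators into two halves.

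The conjecture for quadratic residues asks for error $o(1)$ with a fixed exponent $C$. Our exponent grows as $\epsilon\to0$, because the number of moments needed in \eqref{E:moments} grows. The construction in \cite{Li23} for $\mathbb F_2^n$ has the same limitation. It would be interesting to remove it, and to bring $C$ close to the value $1+\delta$ which a random set achieves.

Finally, the theorem of \cite{Mra16} holds in every finite group. We have treated cyclic groups, and \cite{Li23} treats $\mathbb F_2^n$. Both arguments need short hashes of a product $xy$ which can be computed with little communication between the holders of $x$ and $y$. We do not see how to obtain these in a group such as $\mathrm{SL}_2(\mathbb F_p)$, and an explicit construction there would seem to require a different idea.

\begin{thebibliography}{DORS08}

\bibitem[BDT17]{BDT17} A. Ben-Aroya, D. Doron and A. Ta-Shma. An efficient reduction from two-source to non-malleable extractors: achieving near-logarithmic min-entropy. In \emph{Proc. STOC}, 2017.

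\bibitem[BGLZ15]{BGLZ15} A. Bhowmick, A. Gabizon, T. H. L\^e and D. Zuckerman. Deterministic extractors for additive sources. In \emph{Proc. ITCS}, 2015.

\bibitem[CG88]{CG88} B. Chor and O. Goldreich. Unbiased bits from sources of weak randomness and probabilistic communication complexity. \emph{SIAM J. Comput.}, 17(2):230--261, 1988.

\bibitem[CL16]{CL16} E. Chattopadhyay and X. Li. Explicit non-malleable extractors, multi-source extractors, and almost optimal privacy amplification protocols. In \emph{Proc. FOCS}, 2016.

\bibitem[CL22]{CL22} E. Chattopadhyay and J.-J. Liao. Extractors for sum of two sources. In \emph{Proc. STOC}, 2022. arXiv:2110.12652.

\bibitem[CS16]{CS16} G. Cohen and L. J. Schulman. Extractors for near logarithmic min-entropy. In \emph{Proc. FOCS}, 2016.

\bibitem[CZ19]{CZ19} E. Chattopadhyay and D. Zuckerman. Explicit two-source extractors and resilient functions. \emph{Ann. of Math.}, 189(3):653--705, 2019.

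\bibitem[DORS08]{DORS08} Y. Dodis, R. Ostrovsky, L. Reyzin and A. Smith. Fuzzy extractors: how to generate strong keys from biometrics and other noisy data. \emph{SIAM J. Comput.}, 38(1):97--139, 2008.

\bibitem[GUV09]{GUV09} V. Guruswami, C. Umans and S. Vadhan. Unbalanced expanders and randomness extractors from Parvaresh--Vardy codes. \emph{J. ACM}, 56(4), 2009.

\bibitem[KS18]{KS18} S. V. Konyagin and I. D. Shkredov. On subgraphs of random Cayley sum graphs. \emph{European J. Combin.}, 70:61--74, 2018.

\bibitem[KT22]{KT22} I. Kalev and A. Ta-Shma. Unbalanced expanders from multiplicity codes. In \emph{Proc. APPROX/RANDOM}, 2022.

\bibitem[Lew26]{Lew26} M. Lewko. The Vinogradov system in finite fields and two-source extractors with arbitrarily small min-entropy rate. arXiv:2611.34837, 2026.

\bibitem[Li23]{Li23} X. Li. Two source extractors for asymptotically optimal entropy, and (many) more. In \emph{Proc. FOCS}, 2023. arXiv:2303.06802.

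\bibitem[Li26]{Li26} X. Li. Asymptotically optimal two source extractors for arbitrary constant entropy rate. arXiv:2611.32086, 2026.

\bibitem[Lit88]{Lit88} N. Littlestone. Learning quickly when irrelevant attributes abound: a new linear-threshold algorithm. \emph{Machine Learning}, 2:285--318, 1988.

\bibitem[Mra16]{Mra16} R. Mrazovi\'c. Extractors in Paley graphs: a random model. \emph{European J. Combin.}, 54:154--162, 2016.

\bibitem[NW94]{NW94} N. Nisan and A. Wigderson. Hardness vs randomness. \emph{J. Comput. System Sci.}, 49(2):149--167, 1994.

\bibitem[RRV99]{RRV99} R. Raz, O. Reingold and S. Vadhan. Error reduction for extractors. In \emph{Proc. FOCS}, 1999.

\bibitem[TUZ07]{TUZ07} A. Ta-Shma, C. Umans and D. Zuckerman. Lossless condensers, unbalanced expanders, and extractors. \emph{Combinatorica}, 27(2):213--240, 2007.

\bibitem[Vio14]{Vio14} E. Viola. Extractors for circuit sources. \emph{SIAM J. Comput.}, 43(2):655--672, 2014.

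\bibitem[Zuc07]{Zuc07} D. Zuckerman. Linear degree extractors and the inapproximability of max clique and chromatic number. \emph{Theory Comput.}, 3:103--128, 2007.

\end{thebibliography}

\end{document}
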